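\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fl}{\operatorname{Flag}}
\newenvironment{pf}{\noindent\textbf{Proof.\ \ }}{\quad$\blacksquare$\medskip}

\begin{document}

\title{\textbf{Reduction, reconstruction, and the structure of stochastic differential equations with vanishing Lyapunov exponents}}
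\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the reduction and reconstruction scheme for symmetric stochastic differential equations. If an equation on a compact connected manifold satisfies H\"ormander's condition and its Lyapunov exponents vanish, then it can be solved, starting from a point, by finitely many reconstructions whose phases lie in compact Lie groups. No symmetry is assumed, and no bracket condition is imposed on the linearized flow. This gives a complete description of the hypoelliptic equations with zero Lyapunov spectrum. The proof rests on a decomposition of conservative equations into prime pieces of four types. We also show that the Pinsker factor of a conservative hypoelliptic flow is a smooth, non-random quotient manifold. As applications, we obtain a positive exponent from the topology of the phase space alone and, in bounded domains, from the bracket condition at a single point.
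\end{abstract}

\section{Introduction}

A stochastic differential equation with a symmetry group can be solved in two stages. One first solves a reduced equation on the orbit space, and then recovers the original motion from a horizontal lift and a phase equation in the group. This scheme was established by L\'azaro-Cam\'{\i} and Ortega~\cite{LO}; see also~\cite{DMU}. It takes the symmetry as given, and so it leaves two questions open. Which equations can be solved completely by repeating it? And what is left when no further reduction is possible?

The first question turns out to be the same as an old one about Lyapunov exponents. Since the work of Furstenberg~\cite{Fu1}, Ledrappier~\cite{Le}, Carverhill~\cite{Ca}, and Baxendale~\cite{Ba}, it has been known that the exponents of a stochastic flow can all vanish only if the flow preserves a measure on the projective tangent bundle. When the projective process is non-degenerate, the flow must then be isometric~\cite{Ba}. Accordingly, a bracket condition on the projective bundle is a standard hypothesis in the study of stochastic chaos~\cite{DKK,BBP}. It is also the hypothesis under which Liu, Liu, and Zhang~\cite{LLZ} have recently made the isometry criterion quantitative. When only the equation itself is hypoelliptic, the measurable invariant structures are still smooth (see~\cite[Section 4]{DD} for a result of this kind). But they need not be metrics, and they describe the derivative of the flow rather than the flow. To our knowledge, the equations that carry them have not been determined.

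We will show that \emph{a hypoelliptic equation on a compact connected manifold whose exponents vanish can always be solved by repeated reduction and reconstruction}. Its phase space is a finite tower of fiber bundles
\[
M=M_k\longrightarrow M_{k-1}\longrightarrow\cdots\longrightarrow M_0=\{\text{point}\},
\]
the equation projects to every level, and each step comes from a symmetric equation on a principal bundle. The steps are of two kinds:
\begin{description}
\item[(i)] the fiber is a homogeneous space of a compact structure group;
\item[(ii)] the fiber is a torus, on which the structure group acts by affine maps with virtually solvable linear part.
\end{description}
Conversely, the exponents of such a tower are explicit linear functions of the homology class of the drift. In particular, a volume preserving hypoelliptic equation without drift, or on a manifold with zero first Betti number, is either integrable in this sense or chaotic, and never both.

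Section~\ref{s2} sets up reductions without reference to a symmetry group. Section~\ref{s3} answers the second question above for conservative equations. Every such equation is, up to finite coverings, a tower of prime pieces, and each piece is either a reconstruction in a finite dimensional group or is modeled on the volume preserving or Hamiltonian algebras of Cartan. Section~\ref{s4} contains the main result. We prove it in a relative form, which also covers extensions of dissipative equations. In Section~\ref{s5} we split an arbitrary conservative hypoelliptic equation into an integrable quotient and an extension with completely positive entropy. Section~\ref{s6} contains examples. They show, for instance, that every volume preserving hypoelliptic equation on a $K3$ surface or on a closed hyperbolic manifold has a positive exponent, and that the same is true in any bounded domain as soon as the brackets span at one point.

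Several ideas are borrowed. The form of the main theorem is modeled on Furstenberg's structure theorem for distal flows~\cite{Fu2}, although our flows need not be distal. Section~\ref{s3} is a global counterpart of Guillemin's formal Jordan--H\"older decomposition~\cite{Gu1}. It uses Cartan's classification of primitive algebras, and its treatment of invariant foliations adapts Molino's~\cite{Mol}. The entropy argument in Section~\ref{s4} is a form of the invariance principle of~\cite{Le,Ba,Cr,AV}.

\section{Reductions of transitive stochastic differential equations}\label{s2}

A {\bfi system} is a smooth manifold $M$ with complete smooth vector fields $X_0,\dots,X_r$. It stands for the Stratonovich equation
\begin{equation}\label{sde}
\delta x_t=X_0(x_t)\,\delta t+\sum_{i=1}^rX_i(x_t)\,\delta B^i_t ,
\end{equation}
where $B$ is a Brownian motion in $\R^r$. The free product $\cG$ of $r+1$ copies of $\R$ acts on every system, the $i$th copy acting by the flow $e^{tX_i}$. Let $\cX$ be the linear span of the fields $g_*X_i$, $g\in\cG$. By Sussmann's theorem~\cite{Su}, the orbits of $\cG$ are connected immersed submanifolds, and their tangent spaces are the values of $\cX$.

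\begin{definition}
A system is {\bfi transitive} if it has only one orbit. A {\bfi reduction} is a $\cG$-equivariant surjective submersion $\pi:M\to Q$ between systems.
\end{definition}

If $M$ is connected and the Lie algebra generated by $X_0,\dots,X_r$ spans $TM$, then the system is transitive. Thus transitivity is weaker than any of the usual forms of H\"ormander's condition.

\begin{definition}\label{defint}
A reduction $\pi:M\to Q$ is {\bfi associated} to a Lie group $G$ if $M=P\times_GF$, where $P\to Q$ is a principal $G$-bundle and $F$ is a $G$-manifold, and the $X_i$ are induced by $G$-invariant vector fields $\widetilde X_i$ on $P$. It is {\bfi elementary} if, in addition, one of the following holds:
\begin{description}
\item[(i)] $G$ is compact, possibly finite, and is transitive on $F$;
\item[(ii)] $F=\T^d$ and $G=\T^d\rtimes\Lambda$, with $\Lambda\subset GL(d,\mathbb Z)$ virtually solvable.
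\end{description}
A finite composition of elementary reductions is called {\bfi integrable}. A system is integrable if its reduction to a point is.
\end{definition}

An associated reduction is undone by the Reconstruction Theorem of~\cite[Section 3]{LO}. Let $d_t$ be the horizontal lift to $P$ of a solution on $Q$, with respect to a connection form $A$. The solutions on $M$ that cover it are $[d_tg_t,y]$, $y\in F$, where
\[
\delta g_t\,g_t^{-1}=A(\widetilde X_0)(d_t)\,\delta t+\sum_iA(\widetilde X_i)(d_t)\,\delta B^i_t,\qquad g_0=e .
\]
For an elementary reduction the phase $g_t$ stays in a compact group, and in case (ii) it is given by a quadrature.

\subsection{The group of a fiber}

In the rest of this section and in the next one, $\pi:M\to Q$ is a reduction of a transitive system. We do not assume that $M$ is compact. Fix $q\in Q$, let $\cG_q$ be its stabilizer, and put
\[
F=\pi^{-1}(q),\qquad \Gamma=\{g|_F\mid g\in\cG_q\},\qquad \ff=\{\xi|_F\mid \xi\in\cX\text{ is tangent to }F\}.
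\]
The group $\Gamma$ is transitive on $F$ and leaves $\ff$ invariant. Since the elements of $\cX$ are projectable and span $TM$, the space $\ff$ spans $TF$.

A {\bfi smooth family} in $\cG$ is a product $g_s=e^{t_1(s)X_{i_1}}\cdots e^{t_m(s)X_{i_m}}$, with the $t_j$ smooth in a finite dimensional parameter $s$. Its logarithmic derivatives $\partial g_s\circ g_s^{-1}$ lie in $\cX$, and each element of $\cX$ is the initial velocity of a smooth family that starts at the identity. By the inverse function theorem, each point $x$ of a transitive system has a {\bfi local section}, that is, a smooth family $\sigma(y)$, defined for $y$ near $x$, with $\sigma(x)=e$ and $\sigma(y)x=y$. In particular $\pi$ is locally trivial.

Suppose that the initial velocity $\xi$ of $g_s$ is tangent to $F$, and let $\sigma$ be a local section at $q$. Then $\sigma(g_sq)^{-1}g_s$ fixes $q$ and has the same initial velocity. So every $\xi\in\ff$ is the initial velocity of a smooth family in $\Gamma$. In the same way, this family can be chosen to fix a given zero of $\xi$. We will use the following consequences.
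\begin{itemize}
\item A subspace of $T_xF$ that is invariant under the stabilizer $\Gamma_x$ extends to a smooth $\Gamma$-invariant subbundle.
\item The fields in $\ff$ preserve every $\Gamma$-invariant distribution and volume.
\item If $W\subset\ff$ is a $\Gamma$-invariant subspace, then $[\ff,W]$ lies in the $C^\infty$ closure of $W$.
\end{itemize}

A {\bfi block} is a nonempty closed embedded submanifold $C\subset F$ such that, for each $\gamma\in\Gamma$, either $\gamma C=C$ or $\gamma C\cap C=\emptyset$. The connected components of a block are blocks.

\begin{lemma}\label{block}
If $C$ is a block, then $\pi$ is a composition of reductions $M\to M'\to Q$, and $C$ is a fiber of the first one.
\end{lemma}

\begin{pf}
The sets $gC$, $g\in\cG$, partition $M$. Let $R\subset M\times M$ be the corresponding equivalence relation. Let $\sigma$ be a local section on a neighborhood $U$ of a point with class $C'$. The diffeomorphism $(y,z)\mapsto(y,\sigma(y)z)$ of $U\times M$ takes $U\times C'$ onto $R\cap(U\times M)$. Hence $R$ is a closed submanifold whose first projection is a submersion. By Godement's criterion, $M'=M/R$ is a manifold and $M\to M'$ is a submersion. The flows and $\pi$ descend to $M'$.
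\end{pf}

We call $\pi$ {\bfi prime} if $F$ is connected, has positive dimension, and has no connected blocks other than its points and itself. By Lemma~\ref{block} and induction on the dimension, every reduction is a composition of prime reductions and a covering. The next lemma is our main source of blocks.

\begin{lemma}\label{kernel}
Let $W$ be a $\Gamma$-invariant vector space of smooth sections of a $\Gamma$-equivariant vector bundle over $F$. Put $W_x=\{w\in W\mid w(x)=0\}$. Then $C=\{y\mid W_y=W_x\}$ is a block, and its tangent space at $x$ is
\[
K_x=\{v\in T_xF\mid\text{every }w\in W_x\text{ has zero derivative along }v\}.
\]
If $\pi$ is prime and $K_x\neq0$, then $W_y=0$ for all $y\in F$.
\end{lemma}

\begin{pf}
By transitivity, the codimension $k$ of $W_y$ and the dimension of $K_y$ do not depend on $y$. So $C$ is the common zero set of $W_x$, and it is closed. Choose $w_1,\dots,w_k\in W$ with independent values at $x$. Near $x$, each $w\in W$ can be written as $\sum_ja_j^ww_j$ with smooth coefficients, and $W_y$ consists of the sections $w-\sum_ja^w_j(y)w_j$. Thus $C$ is locally a common level set of the functions $a^w_j$, and the common kernel of their differentials at $y$ is $K_y$. By the constant rank theorem, $C$ is a submanifold with tangent space $K_x$. Its translates are equal or disjoint by definition. If $\pi$ is prime and $K_x\ne0$, then $C=F$, so the elements of $W_x$ vanish identically.
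\end{pf}

\begin{corollary}\label{fol}
Let $\pi$ be prime and let $D\subset TF$ be a nonzero $\Gamma$-invariant integrable subbundle. Then every smooth first integral of $D$ is constant, and a field in $\ff$ that is tangent to $D$ at one point is tangent to $D$ everywhere.
\end{corollary}

\begin{pf}
Apply Lemma~\ref{kernel} to the space of first integrals and to the image of $\ff$ in the sections of $TF/D$. In both cases $K_x\supset D_x$. In the second case this holds because the transverse components of a field that preserves $D$ are constant on plaques.
\end{pf}

\subsection{Invariant measures}

We call $\pi$ {\bfi conservative} if $\Gamma$ preserves a probability measure on $F$. We call it {\bfi amenable} if $\Gamma$ preserves a probability measure on the bundle $\Fl(TF)$ of complete flags. A transitive system is conservative if its reduction to a point is.

\begin{lemma}\label{meas}
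\begin{description}
\item[(i)] There is at most one $\Gamma$-invariant probability measure on $F$, and it has a smooth positive density.
\item[(ii)] Let $N\to F$ be a smooth $\cG_q$-equivariant map, where smooth families act smoothly on $N$. Let $\kappa_y$ be a Borel family of probability measures on its fibers. Suppose that for each $g\in\cG_q$ we have $g_*\kappa_y=\kappa_{gy}$ for Lebesgue almost every $y$. Then, after a change on a null set, this holds for all $g$ and $y$.
\item[(iii)] If a composition $M\to M'\to Q$ is conservative (respectively, amenable), then so are both factors.
\end{description}
\end{lemma}

\begin{pf}
Restrict a local section $\sigma$ at $x\in F$ to $F$, so that it takes values in $\cG_q$. For $y$ near $x$, the map $u\mapsto\sigma(u)y$ is a diffeomorphism from a fixed small neighborhood of $x$ in $F$ onto a neighborhood of $x$.

\textbf{(i)} An invariant measure $m$ equals $\int\rho(u)\,\sigma(u)_*m\,du$ for a smooth probability density $\rho$ concentrated near $x$. The change of variables $u\mapsto\sigma(u)y$ shows that this average has a smooth density near $x$. By transitivity the density is positive, and the ratio of two invariant densities is constant.

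\textbf{(ii)} By Fubini's theorem there is $y$ near $x$ such that $\kappa_{\sigma(u)y}=\sigma(u)_*\kappa_y$ for almost all $u$. So $\kappa$ has a weakly continuous version near each point, and hence globally. This version is equivariant everywhere, by continuity.

\textbf{(iii)} Let $F'$ be the image of $F$ in $M'$, and let $C_y$ be the fibers of $F\to F'$. A flag in $T_xF$, with $x\in C_y$, induces flags in $T_yF'$ and in $T_xC_y$ by projection and intersection. Both constructions are Borel and equivariant. The first carries an invariant measure on $\Fl(TF)$ to one on $\Fl(TF')$. The second gives an invariant measure on the bundle over $F'$ with fibers $\Fl(TC_y)$. By (i) and (ii), it has an everywhere equivariant disintegration, so $M\to M'$ is amenable. The conservative case is the same without the flags.
\end{pf}

\section{Decomposition of conservative equations}\label{s3}

We now determine the prime conservative reductions. We write $H\subset GL(T_xF)$ for the Zariski closure of the linear isotropy group $\{T_x\gamma\mid\gamma\in\Gamma_x\}$. Its Lie algebra contains the linearization of every field in $\ff$ that vanishes at $x$.

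\begin{theorem}[Decomposition Theorem]\label{decomp}
A conservative reduction of a transitive system is a composition of prime conservative reductions and a finite covering. A prime conservative reduction is of one of the following types.
\begin{description}
\item[(i) Compact.] $F$ is compact and $\Gamma$ preserves a Riemannian metric.
\item[(ii) Toral.] $F=\T^d$ and $\Gamma=\T^d\rtimes\Lambda$, with $\Lambda\subset GL(d,\mathbb Z)$.
\item[(iii) Lattice.] $\ff$ is the Lie algebra of a connected semisimple group $G$ without compact factors, and $F=G/\Delta$ for a lattice $\Delta$.
\item[(iv) Cartan.] There is a $\Gamma$-invariant foliation of $F$ such that the fields in $\ff$ tangent to it have finite codimension in $\ff$. The closure of the space of their Taylor series along a leaf contains, as a transitive ideal, a direct sum of copies of the algebra of all divergence free, or all Hamiltonian, formal vector fields on $\R^n$ or $\mathbb C^n$, $n\ge2$.
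\end{description}
In cases (i)--(iii) the reduction is associated to a Lie group, which is compact in case (i) and equal to $\Gamma$ in case (ii). In cases (iii) and (iv) the group $H$ is not amenable.
\end{theorem}

The proof uses two groups of classical results. The first concerns a lattice $\Delta$ in a simply connected Lie group $G$.
\begin{description}
\item[(L1)] If $A\subset G$ is a closed connected abelian normal subgroup, then the identity component of $\overline{A\Delta}$ is solvable (Auslander; \cite[Theorem 8.24]{Ra}).
\item[(L2)] If $G$ is solvable, its nilradical has compact orbits on $G/\Delta$. If $G$ is nilpotent, so does its center (Mostow and Malcev; \cite[Chapters II and III]{Ra}).
\end{description}
The second is Cartan's classification in its real form~\cite{Gu2,MT,Sh}.
\begin{description}
\item[(C)] Let $P$ be an infinite dimensional real linearly compact Lie algebra. Let $P^0$ be a maximal proper subalgebra that is open and contains no nonzero ideal. Then $P$ has a simple closed ideal $S$ that lies in every nonzero closed ideal. It is isomorphic to the algebra of all, all divergence free, all Hamiltonian, or all contact formal vector fields on $\R^n$ or $\mathbb C^n$, and $S^0=S\cap P^0$ corresponds to the fields that vanish at the origin.
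\end{description}
The subalgebra $S^0$ is preserved by continuous isomorphisms, because it consists of the $\xi$ for which $\operatorname{ad}\xi$ leaves arbitrarily small open subspaces invariant. Indeed, the elements of $S^0$ preserve the filtration by order of vanishing. Conversely, suppose that $\xi(0)\neq0$ and that $\operatorname{ad}\xi$ preserves an open subspace of $S^0$. Then all fields of high order vanish on the formal integral curve of $\xi$. Take a linear function $\ell$ with $\ell(\xi(0))\ne0$. The field $\ell^Nv$, for a suitable constant vector $v$, or the field with Hamiltonian $\ell^N$, gives a contradiction in each of the four families.

\medskip
\noindent\textbf{Proof of Theorem~\ref{decomp}.\ \ }The first assertion follows from Lemmas~\ref{block} and~\ref{meas}, since a discrete transitive set with an invariant probability is finite. Let $\pi$ be prime, and let $m$ be the invariant smooth probability on $F$.

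\medskip
\noindent\textbf{Step 1: integration of $\ff$ when it is finite dimensional.} In this case $\ff$ is a Lie algebra. Take a basis $\xi_1,\dots,\xi_N$ and smooth families $\gamma^j_s$ in $\Gamma$ with these initial velocities, and put $\Phi(t)=\gamma^1_{t_1}\cdots\gamma^N_{t_N}$. Then $\partial_i\Phi\circ\Phi^{-1}=\sum_ja_{ij}(t)\xi_j$, where the matrix $a$ is smooth and $a(0)=I$. Given $c\in\R^N$, solve $\sum_i\dot t_ia_{ij}(t)=c_j$ with $t(0)=0$. For small $s$, the map $\Phi(t(s))$ is the flow of $\sum c_j\xi_j$ on all of $F$. So the fields in $\ff$ are complete, and their flows lie in $\Gamma$.

By~\cite{Pa}, the simply connected group $G$ with Lie algebra $\ff$ acts on $F$, and this action is transitive. Consider the connected subgroup that corresponds to a nonzero $\Gamma$-invariant ideal of $\ff$. Its orbits are permuted by $\Gamma$ and have positive dimension. Since $\pi$ is prime,
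\begin{equation}\label{star}
\text{if one of these orbits is compact, then it equals }F.
\end{equation}

\noindent\textbf{Step 2: $\ff$ is semisimple.} Write $\ff=\mathfrak c\oplus\mathfrak s$, where $\mathfrak c$ is the sum of the compact simple ideals. Suppose that $\mathfrak c\ne0$. By~\eqref{star} the corresponding compact group $K$ is transitive. The $K$-invariant vector fields on $F$ form the Lie algebra of the compact group $N_K(K_x)/K_x$. They include $\mathfrak s$, so $\mathfrak s=0$. The negative of the Killing form induces a $\Gamma$-invariant metric on the spaces $T_yF=\ff/\ff_y$. This is case (i).

Suppose that $\mathfrak c=0$. The map $y\mapsto\ff_y$ takes $m$ to a $G$-invariant probability on a Grassmannian. A unipotent one-parameter group acting on a Grassmannian fixes each of its recurrent points. By Poincar\'e recurrence and continuity, every $\ff_y$ is normalized by all ad-nilpotent elements, and these span $\ff$. Thus $\ff_y$ is an ideal, so it is independent of $y$, and therefore zero. This is case (iii). By Borel's density theorem $H$ contains $\operatorname{Ad}G$, so it is not amenable.

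\medskip
\noindent\textbf{Step 3: $\ff$ is finite dimensional and not semisimple.} Let $\fa$ be the last nonzero term in the derived series of the radical, and let $A\subset G$ be the corresponding closed connected subgroup. Since $\fa$ is abelian, $\fa_y$ is constant along the orbits of $A$. Lemma~\ref{kernel} gives $\fa_y=0$ for all $y$. So a basis $\eta_1,\dots,\eta_l$ of $\fa$ is a frame of an invariant foliation $D$.

Let $\xi\in\ff$ vanish at $x$. By Corollary~\ref{fol}, $\xi=\sum f_j\eta_j$ with smooth functions $f_j$. For $\eta\in\fa$ the bracket $[\eta,\xi]=\sum(\eta f_j)\eta_j$ lies in $\fa$, so each $\eta f_j$ is constant. These constants vanish, by Poincar\'e recurrence for the flow of $\eta$. Corollary~\ref{fol} now shows that the $f_j$ are constant, so $\xi=0$. Hence $F=G/\Delta$, where $\Delta$ is a lattice.

Smooth functions on $G/\overline{A\Delta}$ give first integrals of $D$, so $\overline{A\Delta}=G$. By (L1), $G$ is solvable. By (L2) and~\eqref{star} its nilradical is transitive, and so equals $G$ for reasons of dimension. The same argument, applied to the center, shows that $G$ is abelian. Thus $F$ is a torus, and $\Gamma$ contains and normalizes its translations. This is case (ii).

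\medskip
\noindent\textbf{Step 4: the formal algebra when $\ff$ is infinite dimensional.} Let $D$ be a nonzero $\Gamma$-invariant integrable subbundle of least rank, possibly $TF$. Let $\fk\subset\ff$ be the space of fields tangent to $D$. By Corollary~\ref{fol}, $\fk$ spans $D$ and has finite codimension in $\ff$. Let $L$ be the closure of the space of Taylor series at $x$ of the restrictions of these fields to the leaf through $x$. It is a transitive linearly compact Lie algebra of formal vector fields. The group $\Gamma_x$ acts on it by continuous automorphisms that preserve the isotropy subalgebra $L^0$.

The algebra $L$ is infinite dimensional. Otherwise there is $k$ such that an element of $L$ with zero $k$-jet is zero. Apply Lemma~\ref{kernel} to the leafwise $k$-jets of the fields in $\fk$. A field whose leafwise $k$-jet vanishes at $x$ is flat along the leaf at $x$, so $K_x\supset D_x$. It follows that $\fk$ is finite dimensional, which is a contradiction.

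Next we claim that
\begin{equation}\label{nosub}
\text{no $\Gamma_x$-invariant subalgebra lies strictly between $L^0$ and $L$.}
\end{equation}
Such a subalgebra would define an invariant subbundle $E$ with $0\ne E\subsetneq D$. Let $u,v$ be local sections of $E$, and choose $\xi,\eta\in\fk$ with the same values at $x$. Then $[\xi-u,\eta-v](x)=0$. The brackets $[\xi,v]$ and $[u,\eta]$ are sections of $E$, and $[\xi,\eta](x)\in E_x$. Hence $[u,v](x)\in E_x$. So $E$ is integrable, contrary to the choice of $D$.

\medskip
\noindent\textbf{Step 5: the minimal ideals of $L$.} Choose a maximal proper subalgebra $A\supset L^0$, and let $I$ be the largest ideal of $L$ contained in $A$. It is closed. Put $J=\bigcap_{\gamma\in\Gamma_x}\gamma I$. The subalgebra $L^0+J$ is invariant and lies in $A$, so $J\subset L^0$ by~\eqref{nosub}. By transitivity $L^0$ contains no nonzero ideal, so $J=0$. By linear compactness, some finite intersection of the ideals $\gamma I$ already lies in the open subspace $L^0$, and is therefore zero. Write
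\[
I_1\cap\dots\cap I_p=0,\qquad I_j=\gamma_jI,\quad A_j=\gamma_jA,
\]
with $p$ minimal. The algebras $L/I_j$ are isomorphic, and $L$ embeds in their product. So they are infinite dimensional, and (C) applies to each pair $(L/I_j,A_j/I_j)$.

The nonzero closed ideal $\bigcap_{i\neq j}I_i$, which is $L$ if $p=1$, maps isomorphically onto a closed ideal of $L/I_j$. It therefore contains a closed ideal $S_j$ of $L$ that maps isomorphically onto the simple ideal $S$, and $S_j^0=S_j\cap A_j$. Since $S_i\subset I_j$ for $i\ne j$, the $S_j$ commute and their sum is direct. A nonzero closed ideal of $L$ has nonzero image in some $L/I_j$. It then does not commute with $S_j$, and so it contains $S_j$. Thus the $S_j$ are exactly the minimal closed ideals. Consequently $\Gamma_x$ permutes the $S_j$, and it also permutes the $S_j^0$.

The invariant subalgebra $L^0+\sum S^0_j$ lies in $A_1$, so it equals $L^0$ by~\eqref{nosub}. The invariant subalgebra $L^0+\sum S_j$ is larger than $L^0$, so it equals $L$. If $\sum s_j\in L^0$ with $s_j\in S_j$, then $s_j\in A_j$ for each $j$. Therefore
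\[
D_x=L/L^0=\bigoplus_jS_j/S_j^0 .
\]
Here $S_j^0$ acts on the $j$th summand by its usual linear isotropy, and it acts trivially on the others.

Each element of $L^0$ has the same linear part on $D_x$ as some $\xi\in\fk$ with $\xi(x)=0$. The linearization of $\xi$ on $T_xF$ takes values in $D_x$, and it has zero trace because $\xi$ preserves $m$. So its trace on $D_x$ is zero. This excludes the full and the contact algebras, which contain dilations. We are in case (iv). The Lie algebra of $H$, restricted to $D_x$, contains a copy of $\mathfrak{sl}(2,\R)$, so $H$ is not amenable.

\medskip
\noindent\textbf{Step 6: the principal bundle.} In case (i) let $G'$ be the isometry group of $F$. In case (ii) let $G'=\Gamma$. In case (iii) let $G'$ be the affine group of the connection for which the fields in $\ff$ are parallel. In each case $G'$ is a Lie transformation group that contains $\Gamma$, and smooth families in $\Gamma$ are smooth maps into $G'$. Put
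\[
P=\{g\circ h:F\to\pi^{-1}(gq)\mid g\in\cG,\ h\in G'\}.
\]
The local sections on $Q$ make $P$ a smooth principal $G'$-bundle over $Q$. Evaluation identifies $P\times_{G'}F$ with $M$. Composition with $e^{tX_i}$ defines smooth flows on $P$ that commute with $G'$, and their generators induce the $X_i$.\quad$\blacksquare$

\begin{proposition}\label{amen}
An amenable reduction of a transitive system is integrable. In particular, its fibers are compact.
\end{proposition}

\begin{pf}
A finite covering is elementary, by Step 6 with $G'$ a permutation group. By Lemma~\ref{meas}(iii) we may therefore assume that the reduction is prime. Disintegrate the invariant measure on $\Fl(TF)$ over $F$. By Lemma~\ref{meas}, $\Gamma_x$ preserves a probability measure on $\Fl(T_xF)$. A linear group that preserves a probability measure on the manifold of complete flags has amenable Zariski closure (Moore~\cite{Moo}; see~\cite[Section 3.2]{Zi}). So $H$ is amenable, and the reduction is of compact or toral type. In the toral case, $\Lambda$ is a discrete subgroup of $H$. It is therefore amenable, and hence virtually solvable by the Tits alternative~\cite{Ti}.
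\end{pf}

\section{Vanishing exponents and integrability}\label{s4}

From now on $M$ is compact. Equation~\eqref{sde} then generates a stochastic flow of diffeomorphisms $\varphi_t$, and the $C^2$ norms of $\varphi_t^{\pm1}$ have finite moments~\cite{Ku}. Given a stationary probability measure $\nu$, the Lyapunov exponents of $T_x\varphi_t$ are defined for almost every noise path and $\nu$-almost every $x$. The {\bfi vertical exponents} of a reduction $\pi$ are those of the restriction of $T\varphi_t$ to $\ker T\pi$. We recall that the exponents of a block triangular cocycle are those of its diagonal blocks.

\begin{lemma}\label{supp}
The smallest closed subgroup of $\operatorname{Diff}^1(M)$ that contains $\varphi_t$ almost surely, for each $t>0$, is the closure of the image of $\cG$. A $\cG$-invariant probability measure carried by one orbit is stationary and ergodic.
\end{lemma}

\begin{pf}
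By the support theorem for flows~\cite[Section 5.7]{Ku}, the support of the law of $\varphi_t$ is the closure of the set of time $t$ maps of $X_0+\sum u_iX_i$, with $u$ piecewise constant. These maps are limits of elements of $\cG$, by Trotter's formula. Conversely, $u=0$ gives $e^{tX_0}$, and a single control $u_i=s/t$ with $t\to0$ gives $e^{sX_i}$. This proves the first claim.

It follows that an invariant measure $\nu$ is almost surely preserved by $\varphi_t$. If a set $A$ is invariant for the diffusion, then $1_A\nu$ is almost surely preserved as well, so it is $\cG$-invariant. By Lemma~\ref{meas}(i), applied to the orbit, it is a multiple of $\nu$.
\end{pf}

The following is our main result.

\begin{theorem}[Integrability Theorem]\label{main}
Consider a system on a compact manifold $M$, a stationary probability measure $\nu$, and an orbit $O$ with $\nu(O)>0$.
\begin{description}
\item[(i)] If all the Lyapunov exponents vanish almost everywhere, then $O$ is a compact submanifold, the system on $O$ is integrable, and $\nu$ is $\cG$-invariant.
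\item[(ii)] More generally, let $\pi:M\to Q$ be a reduction onto a transitive system, with $\pi_*\nu$ equivalent to Lebesgue measure. If all the vertical exponents vanish almost everywhere, then $O$ is a compact submanifold and $\pi|_O:O\to Q$ is an integrable reduction.
\end{description}
\end{theorem}

\begin{pf}
We prove (ii). The same argument gives (i) when $Q$ is a point. Let $V=\ker T\pi$. The system lifts to the compact manifold $N=\Fl(V)$, and $\nu$ lifts to a stationary measure $\kappa$ by the Krylov--Bogolyubov argument. Let $p:N\to Q$ be the projection and let $\kappa_q$ be the conditional measures on its fibers. We will show that these measures are equivariant.

Fix $\tau>0$, and let $f_1,f_2,\dots$ be the increments of the flow on $N$ over consecutive intervals of length $\tau$. Let $z_0$ be independent of them, with law $\kappa$. Put
\[
\mathbf f=(f_1,\dots,f_n),\qquad \Phi_n=f_n\circ\cdots\circ f_1,\qquad z_n=\Phi_n(z_0),\qquad q_n=p(z_n).
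\]
Let $R_n$ be the norm of the inverse of the restriction of $T_{z_0}\Phi_n$ to $\ker Tp$. The tangent spaces to the flag manifolds form an invariant subbundle of $\ker Tp$, and the quotient is the pullback of $V$. On this subbundle, the derivative and its inverse are bounded by a constant times a power of the condition number of the derivative on $V$. So all exponents on $\ker Tp$ vanish. The $L^1$ convergence in Kingman's theorem gives
\begin{equation}\label{sublin}
E\log(1+R_n)=o(n).
\end{equation}

Consider the conditional mutual information $I_n=I(z_n;\mathbf f\mid q_n)\in[0,\infty]$. By the chain rule,
\[
I_n=I(z_n;f_n\mid q_n)+I(z_n;f_1,\dots,f_{n-1}\mid q_n,f_n).
\]
The first term is $I_1$, by stationarity. Given $f_n$, the variables $z_n$ and $z_{n-1}$ determine each other, as do $q_n$ and $q_{n-1}$. Moreover $f_n$ is independent of $(z_0,f_1,\dots,f_{n-1})$. So the second term is $I_{n-1}$, and $I_n=nI_1$.

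Embed $N$ in some $\R^l$, and write $[z]$ for the dyadic cube of side $2^{-k}$ that contains $z$. Denote Shannon entropy by $\mathsf H$. By stationarity and independence, $\mathsf H([z_n]\mid q_n)=\mathsf H([z_0]\mid q_0,\mathbf f)$. The pairs $(q_n,\mathbf f)$ and $(q_0,\mathbf f)$ determine each other. Hence
\[
I([z_n];\mathbf f\mid q_n)=\mathsf H([z_0]\mid q_0,\mathbf f)-\mathsf H([z_n]\mid q_0,\mathbf f)\le\mathsf H([z_0]\mid[z_n],q_0,\mathbf f)\le E\log\mathcal N_k ,
\]
where $\mathcal N_k$ is the number of cubes that meet $\Phi_n^{-1}([z_n]\cap p^{-1}(q_n))$. With $C$ independent of $n$ and $k$, we have
\[
\mathcal N_k\le C(1+\|\Phi_n^{-1}\|_{C^1})^l,\qquad \limsup_{k\to\infty}\mathcal N_k\le C(1+R_n)^l .
\]
Let $k\to\infty$ and use Fatou's lemma. This gives $nI_1\le\log C+l\,E\log(1+R_n)$, and so $I_1=0$ by~\eqref{sublin}.

Thus $z_1$ and $f_1$ are conditionally independent given $q_1$. In other words, almost every value $g$ of $f_1$ satisfies
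\begin{equation}\label{equiv}
g_*\kappa_q=\kappa_{\bar gq}\quad\text{for Lebesgue almost every }q,
\end{equation}
where $\bar g$ is the map induced on $Q$. Fix a smooth volume $v$ on $Q$ and put $\kappa'=\int\kappa_q\,dv(q)$. Then~\eqref{equiv} is equivalent to
\[
g_*\kappa'=\Big(\frac{d\bar g_*v}{dv}\circ p\Big)\,\kappa'.
\]
So the fiber preserving diffeomorphisms that satisfy it form a closed subgroup of $\operatorname{Diff}^1(N)$. As $\tau$ was arbitrary, Lemma~\ref{supp} shows that~\eqref{equiv} holds for all $g\in\cG$. By Lemma~\ref{meas}(ii), applied to the reduction of $Q$ to a point, we may assume that it holds for every $q$.

The orbit $O$, with its own manifold structure, is a transitive system, and $\pi|_O$ is a reduction. The mass that $\kappa_q$ gives to the flags based on $O$ is independent of $q$, so it equals $\nu(O)>0$. Restrict $\kappa_q$ to these flags, normalize it, and intersect each flag with $T_xO\cap V_x$. The resulting measure shows that $\pi|_O$ is amenable. By Proposition~\ref{amen}, $\pi|_O$ is integrable and has compact fibers. Hence $O$ is compact, and therefore embedded.
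\end{pf}

\begin{remark}
\normalfont The condition $\nu(O)>0$ holds for some orbit as soon as the brackets of $X_0,\dots,X_r$ span the tangent space at one point of the support of $\nu$. Some condition of this kind is needed, since~\eqref{sde} includes all deterministic flows. The condition on $\pi_*\nu$ holds, for instance, when the reduced equation is elliptic. No volume is assumed to be preserved.
\end{remark}

We now compute the exponents of integrable systems. For a conservative transitive system with invariant probability $\mu$, the {\bfi drift class} $c\in H_1(M;\R)$ is the asymptotic cycle of $X_0$. It is defined on closed one-forms by
\[
\langle[\alpha],c\rangle=\int_M\alpha(X_0)\,d\mu .
\]

\begin{theorem}\label{char}
Consider a transitive system on a compact manifold $M$.
\begin{description}
\item[(i)] If the system is integrable, then it is conservative. Let $s$ be the total dimension of the toral steps in its tower. There are classes $a_1,\dots,a_s\in H^1(M;\R)$, determined by the monodromy of those steps, such that the exponents of $\mu$ are $\langle a_1,c\rangle,\dots,\langle a_s,c\rangle$, together with $\dim M-s$ zeros.
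\item[(ii)] There is a stationary measure with zero Lyapunov spectrum if and only if the system is integrable and $\langle a_j,c\rangle=0$ for all $j$. That measure is then $\mu$.
\item[(iii)] If the system is conservative and $c=0$, then the top exponent of $\mu$ is positive if and only if the system is not integrable.
\end{description}
\end{theorem}

\begin{pf}
\textbf{(i)} The fiber of each elementary step has a probability measure that is invariant under the structure group. Integrating these measures in succession gives $\mu$. The kernels of the maps $TM\to TM_j$ form an invariant filtration whose quotients are the pullbacks of the vertical bundles of the steps. For a compact step, this bundle has an invariant metric and contributes zero exponents. For a toral step, it is the pullback of the flat bundle $(P/\T^d)\times_\Lambda\R^d$, and the derivative of the flow is parallel transport along the trajectory.

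By the Lie--Kolchin theorem, there is a finite connected Galois cover $\widehat M$ on which the monodromies of all these flat bundles are triangular over $\mathbb C$. Let $\chi_1,\dots,\chi_s$ be the diagonal characters, and let $\alpha_j$ be a closed one-form on $\widehat M$ with periods $\log|\chi_j|$. The exponent of the $j$th diagonal entry is $\lim t^{-1}\int_0^t\langle\alpha_j,\delta x\rangle$. We have
\[
\int_0^t\langle\alpha_j,\delta x\rangle=\sum_{i\ge1}\int_0^t\alpha_j(X_i)\,dB^i+\int_0^t\Big(\alpha_j(X_0)+\frac12\sum_{i\ge1}X_i\big(\alpha_j(X_i)\big)\Big)\,du .
\]
The martingale is $o(t)$. The system on $\widehat M$ is transitive, so the normalized lift $\hat\mu$ of $\mu$ is ergodic by Lemma~\ref{supp}. Since each $X_i$ preserves $\hat\mu$, the exponent is $\int\alpha_j(X_0)\,d\hat\mu$. This integral does not change when $\alpha_j$ is averaged over the deck group, and the averaged form defines $a_j$.

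\textbf{(ii)} This follows from (i), Theorem~\ref{main}(i), and Lemma~\ref{meas}(i).

\textbf{(iii)} The exponents of $\mu$ are constant and have zero sum, so this follows from (ii).
\end{pf}

\section{The largest reduction with zero entropy}\label{s5}

In this section the system is transitive and conservative on a compact manifold $M$. Let $(\Omega,\cF,\mathbb P,\theta_t)$ be the two-sided Wiener space with its shift. The skew-product flow $\Theta_t(\omega,x)=(\theta_t\omega,\varphi_t(\omega)x)$ preserves $\mathbb P\otimes\mu$. The {\bfi relative Pinsker algebra} $\Pi$ is the largest $\Theta_1$-invariant $\sigma$-algebra on $\Omega\times M$ whose entropy relative to $\cF$ is zero. It contains $\cF$, and by definition the flow has completely positive entropy over it. All $\sigma$-algebras are taken modulo null sets.

\begin{theorem}\label{pinsker}
There is a reduction $p:M\to M_*$ such that
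\[
\Pi=\cF\otimes p^{-1}\mathcal B(M_*).
\]
The system on $M_*$ is integrable and has zero Lyapunov spectrum. Every reduction of $M$ onto a system with zero Lyapunov spectrum factors through $p$.
\end{theorem}

\begin{pf}
We first show that $\Pi$ is not random. For a finite partition $\xi$ and an integer $k\ne0$, put
\[
\xi^{(k)}=\cF\vee\bigvee_{j\ge1}\Theta_{jk}^{-1}\xi,\qquad \mathcal T^\pm=\bigcap_{n\ge1}\Big(\cF\vee\bigvee_{j\ge n}\Theta_{\pm j}^{-1}\xi\Big).
\]
We use three standard facts of relative entropy theory~\cite{GTW,Zh}: $\Pi$ is also the relative Pinsker algebra of $\Theta_k$; it contains $\mathcal T^\pm$; and $\mathsf H(\xi\mid\xi^{(k)}\vee\Pi)=\mathsf H(\xi\mid\xi^{(k)})$. As $k\to\infty$, they give
\[
\mathsf H(\xi\mid\Pi)\ge\mathsf H(\xi\mid\xi^{(\pm k)})\ge\mathsf H\Big(\xi\,\Big|\,\cF\vee\bigvee_{j\ge k}\Theta^{-1}_{\pm j}\xi\Big)\longrightarrow\mathsf H(\xi\mid\mathcal T^\pm)\ge\mathsf H(\xi\mid\Pi).
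\]
So $E[1_A\mid\Pi]=E[1_A\mid\mathcal T^+]=E[1_A\mid\mathcal T^-]$ for $A\in\xi$.

Take $\xi=\{A,A^c\}$, where $A$ is a Borel subset of $M$. The partitions $\Theta_j^{-1}\xi$, $j\ge0$, depend only on $x$ and the future of the noise, and the past of the noise is independent of these. So $E[1_A\mid\mathcal T^+]$ is a function of $x$ and the future. Likewise $E[1_A\mid\mathcal T^-]$ is a function of $x$ and the past. As past and future are independent, $E[1_A\mid\Pi]$ is a function of $x$ alone. The products $a(\omega)1_A(x)$ span a dense subspace of $L^2$, and $\cF\subset\Pi$. Therefore
\[
\Pi=\cF\otimes\cA,\qquad\cA=\{A\subset M\mid\Omega\times A\in\Pi\}.
\]

Each $\Theta_t$ commutes with $\Theta_1$ and preserves $\cF$, so it preserves $\Pi$. Applying this to a countable dense family in $\cA$, we see that $\varphi_t$ almost surely maps $L^2(\cA)$ onto itself. The $\mu$-preserving diffeomorphisms with this property form a closed group. By Lemma~\ref{supp}, $\cA$ is $\cG$-invariant.

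We next show that $\cA$ is smooth. Choose fields $Y_1,\dots,Y_l$ of the form $g_*X_i$ that span $TM$ everywhere, and put $g_t=e^{t_1Y_1}\cdots e^{t_lY_l}$. Near $t=0$, the map $t\mapsto g_tx$ is a submersion for every $x$. Let $u\in L^2(\cA)$ and let $\rho_\varepsilon$ be a mollifier. Then $\int u\circ g_t\,\rho_\varepsilon(t)\,dt$ is smooth, lies in $L^2(\cA)$, and tends to $u$. So the invariant space $W=C^\infty(M)\cap L^2(\cA)$ generates $\cA$. It contains the constants. By Lemmas~\ref{kernel} and~\ref{block}, its common level sets are the fibers of a reduction $p:M\to M_*$. Countably many elements of $W$ separate the points of $M_*$, so $\cA=p^{-1}\mathcal B(M_*)$.

By the entropy formula for random diffeomorphisms~\cite{LY}, the relative entropy of a reduced system is the sum of its positive exponents. Since the exponents have zero sum, this entropy vanishes exactly when they all do. Hence $M_*$ has zero spectrum, and it is integrable by Theorem~\ref{main}. The smooth functions on any other reduced system with zero spectrum pull back into $W$, which gives the last claim.
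\end{pf}

\begin{corollary}
The flow has the Kolmogorov property relative to the noise, that is, $\Pi=\cF$, if and only if every finite dimensional subspace of $C^\infty(M)$ that is stable under $X_0,\dots,X_r$ consists of constants.
\end{corollary}

\begin{pf}
Suppose that $M_*$ is not a point. On the lowest nontrivial level of its tower, the flows lie in a compact group and so preserve a metric. The eigenspaces of its Laplacian are finite dimensional and stable. Conversely, let $W$ be a finite dimensional stable space that strictly contains the constants. It is $\cG$-invariant. By Lemmas~\ref{kernel} and~\ref{block}, it defines a nontrivial reduced system that is equivariantly immersed in $W^*$. The flows are orthogonal for the $L^2$ product, so this system has zero spectrum.
\end{pf}

\section{Examples}\label{s6}

\subsection{Chaos forced by topology}

\begin{corollary}
A closed connected manifold $M$ carries a transitive system with zero Lyapunov spectrum if and only if it is an iterated bundle with fibers and structure groups as in Definition~\ref{defint}. In that case $\pi_1(M)$ is virtually polycyclic, $\chi(M)\ge0$, and $\sum_{k\ge2}\dim\pi_k(M)\otimes\mathbb Q<\infty$. On any other closed connected manifold, every conservative transitive system has a positive exponent.
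\end{corollary}

\begin{pf}
Necessity is Theorem~\ref{main}. Given the bundles, take $X_0=0$. At each step, lift the fields already chosen horizontally, and add finitely many sections that span the adjoint bundle. The resulting system is elliptic and integrable, and $c=0$, so Theorem~\ref{char} applies. The three topological properties hold for compact homogeneous spaces. They pass to iterated bundles by the homotopy exact sequence and the multiplicativity of $\chi$.
\end{pf}

The last assertion applies to all closed manifolds of negative curvature, whose fundamental groups contain non-abelian free groups. It also applies to all simply connected closed four-manifolds with $b_2\ge3$, which are rationally hyperbolic~\cite{FHT}.

\subsection{Incompressible flows in bounded domains}

\begin{corollary}
Let $M$ be a compact connected manifold, possibly with boundary, with a smooth volume. Let $X_0,\dots,X_r$ be divergence free and tangent to the boundary, and suppose that their brackets span the tangent space at one point $x$. If $\partial M\neq\emptyset$, or more generally if the orbit $O$ of $x$ is not all of $M$, then the top exponent is positive almost everywhere on the open set $O$.
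\end{corollary}

\begin{pf}
If there is a boundary, extend the fields smoothly to the double of $M$. The normalized volume on $O$ is invariant, so it is stationary and ergodic by Lemma~\ref{supp}. Its exponents have zero sum. If they all vanished, $O$ would be compact by Theorem~\ref{main}. This is impossible for a proper nonempty open subset of a connected manifold.
\end{pf}

In a smoothly bounded planar domain, the bracket hypothesis holds as soon as two of the stream functions fail to Poisson commute. One of the two may be the stream function of the drift.

\subsection{Intermediate rates of stretching}

\begin{corollary}\label{gap}
Consider a conservative transitive system on a compact manifold with finite fundamental group. Either its top exponent is positive, or almost surely $\sup_x\|T_x\varphi_n\|=O(n^{\dim M-1})$ as $n\to\infty$ through the integers.
\end{corollary}

\begin{pf}
If the top exponent is zero, the system is integrable. The flat bundles in the proof of Theorem~\ref{char} then have finite monodromy. So, in a suitable metric, the derivative of the $j$th unit increment of the flow is $U_j+N_j$. Here $U_j$ is block diagonal and isometric, and $N_j$ is strictly block triangular, with at most $\dim M$ blocks. In the expansion of the product of $n$ increments, the terms with $\dim M$ or more factors $N_j$ vanish. The norm of the product is therefore at most
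\[
\sum_{k<\dim M}\Big(\sum_{j\le n}\sup_x\|N_j\|\Big)^k ,
\]
and the law of large numbers gives the bound.
\end{pf}

The same bound holds for every tower of compact steps. The simplest one is $\delta x=\delta B$, $\delta y=u(x)\,\delta t$ on $\T^2$, which preserves no Riemannian metric unless $u$ is constant.

Toral steps with infinite monodromy behave differently. Let $M$ be the mapping torus of a matrix in $SL(2,\mathbb Z)$ with an eigenvalue $\lambda>1$. Let $X_1$ generate the suspension flow, and put $X_0=bX_1$ with $b\in\R$. Let $X_2,\dots,X_r$ be fields that are translations on each torus fiber and that together span its tangent bundle. This system is elliptic and integrable, and its exponents are $0$ and $\pm b\log\lambda$. So the condition on the drift class in Theorem~\ref{char} cannot be dropped.

When $b=0$ the exponents vanish, but $\|T_x\varphi_t\|\ge C\lambda^{|B^1_t|}$ for some $C>0$, and this is not polynomially bounded. So the steps of type (ii) in Definition~\ref{defint} cannot be replaced by compact ones. This is a stochastic counterpart of the example of Bolsinov and Taimanov~\cite{BT}, who found an integrable geodesic flow with positive topological entropy on such a manifold.

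\end{document}
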